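\documentclass[reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6in,9.5in}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\ps}{(-\Delta_p)^s}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\ug}{\underline{g}}
\newcommand{\og}{\overline{g}}
\newcommand{\uD}{\underline{D}}
\newcommand{\oD}{\overline{D}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Tail}{\operatorname{Tail}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{\textit{#1}}}

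\begin{document}

\title[Free Boundary Regularity and Comparison Principles]{Free Boundary Regularity and Comparison Principles for One-Phase Problems driven by the Fractional $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the one-phase free boundary problem
\[
\ps u=f\ \text{ in }\Om\cap\{u>0\},\qquad u/d^s=Q\ \text{ on }\Om\cap\pa\{u>0\},
\]
where $0<s<1$, $1<p<\infty$ and the reaction may be singular: $|f|\le Mu^{-\delta}$ with $\delta<1$. We prove that flat free boundaries of viscosity solutions are $C^{1,\alpha}$, with no restriction on $s$ and $p$. To our knowledge, such a theorem was known only for $p=2$. We deduce that the free boundary of a minimizer of the associated Alt--Caffarelli functional is $C^{1,\alpha}$ on an open dense subset. The proof rests on a Hopf-type comparison principle and a Liouville theorem for the linearized problem, whose kernel is degenerate or singular and may have nonpositive order. The boundary is handled by a barrier of infinite semipositone type.
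\end{abstract}

\maketitle

\section{Introduction}

This paper is about the nonlocal one-phase problem
\begin{equation}\tag{$FB$}\label{FB}
\begin{aligned}
\ps u&=f &&\text{in }\Om\cap\{u>0\},\\
u/d^s&=Q &&\text{on }F(u):=\Om\cap\pa\{u>0\},\\
u&\ge0 &&\text{in }\R^N,
\end{aligned}
\end{equation}
where $\Om\subset\R^N$ is bounded and open, $N\ge2$, $0<s<1$, $1<p<\infty$, and $d$ is the distance to $\{u=0\}$. The datum $Q$ is positive and H\"older continuous, and $|f|\le Mu^{-\delta}$ for some $\delta\in[0,1)$. When $f=0$ and $Q$ is constant, the problem arises from the functional
\begin{equation}\label{energy}
\mathcal J(u)=\frac1{2p}\iint_{\R^N\times\R^N}\frac{|u(x)-u(y)|^p}{|x-y|^{N+sp}}\,dx\,dy+\Lambda\,|\Om\cap\{u>0\}|,\qquad\Lambda>0.
\end{equation}
The main question is the regularity of the free boundary $F(u)$.

The classical model is the Bernoulli problem for the Laplacian. Alt and Caffarelli \cite{AC} proved that the free boundary of a minimizer is $C^{1,\alpha}$ wherever it is flat, and Caffarelli \cite{Ca} extended the theory to viscosity solutions. De Silva \cite{DS} later gave a proof by linearization which allows a right-hand side. For the $p$-Laplacian, see Danielli--Petrosyan \cite{DP} and Lewis--Nystr\"om \cite{LN}.

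The problem for the fractional Laplacian was introduced by Caffarelli, Roquejoffre and Sire \cite{CRSi}. Regularity of flat free boundaries is due to De Silva--Roquejoffre \cite{DR} for $s=\frac12$ and to De Silva--Savin--Sire \cite{DSS} for all $s$. These proofs use the extension to a local problem in one more variable. Ros-Oton and Weidner \cite{RW} dispensed with the extension and treated general linear operators of order $2s$. Their paper is the closest to ours.

For $p\ne2$ there is no extension and no linear structure. Minimizers of \eqref{energy} are H\"older continuous and satisfy a Harnack inequality \cite{Co}, and boundary regularity has been studied in \emph{fixed} smooth domains \cite{IMS,IMS2,IM}. We know of no regularity theorem for the free boundary, for any $s$. One obstacle is the interior theory. The $C^{1,\alpha}$ estimate of \cite{GJS} requires $2\le p<\frac2{1-s}$, and the Lipschitz estimate of \cite{BS} requires $p<\frac2{1-s}$. The argument below uses neither, and it covers all $s$ and $p$.

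We write $J(t)=|t|^{p-2}t$ and $K(h)=|h|^{-N-sp}$. The equation $\ps u=f$ is understood weakly:
\[
\frac12\iint J(u(x)-u(y))(\zeta(x)-\zeta(y))K(x-y)\,dx\,dy=\int f\zeta\,dx
\]
for smooth $\zeta$ with compact support in the set where it is imposed.

\begin{definition}\label{def:visc}
Let $u\ge0$ belong to $C(\Om)\cap W^{s,p}_{loc}(\Om\cap\{u>0\})$, with $\int u^{p-1}(1+|y|)^{-N-sp}dy<\infty$. We call $u$ a viscosity solution of \eqref{FB} if $\ps u=f$ weakly in $\Om\cap\{u>0\}$ and, whenever $x_0\in F(u)$ and $\varphi\in C^2$ satisfies $\varphi(x_0)=0$, $\na\varphi(x_0)\ne0$,
\begin{itemize}
\item[(i)] $u\ge\varphi_+^s$ near $x_0$ implies $|\na\varphi(x_0)|^s\le Q(x_0)$,
\item[(ii)] $u\le\varphi_+^s$ near $x_0$ implies $|\na\varphi(x_0)|^s\ge Q(x_0)$.
\end{itemize}
\end{definition}

Put $\Tail(u,R)=\int_{|y|>R}u^{p-1}K(y)\,dy$. Our first result is the following.

\begin{theorem}[Flat free boundaries]\label{thm:flat}
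Let $0<s<1$, $1<p<\infty$, $0\le\delta<1$ and $0<\tau\le1$. There is $\alpha=\alpha(N,s,p,\delta,\tau)>0$ such that for every $M>0$ there is $\eps_0>0$ with the following property. Let $u$ be a viscosity solution of \eqref{FB} in $B_1$ with
\begin{equation}\label{data}
|f|\le Mu^{-\delta},\qquad [Q]_{C^{0,\tau}(B_1)}\le M,\qquad \Tail(u,1)\le M.
\end{equation}
Suppose that $|Q-1|\le\eps_0$ and $(x_N-\eps_0)_+^s\le u\le(x_N+\eps_0)_+^s$ in $B_1$. Then $F(u)\cap\{|x'|<\frac12\}$ is a $C^{1,\alpha}$ graph in the direction $e_N$. Moreover, at each of its points $x_0$ there is a unit vector $\nu$ such that
\begin{equation}\label{expansion}
\big(h\cdot\nu-C|h|^{1+\alpha}\big)_+^s\le\frac{u(x_0+h)}{Q(x_0)}\le\big(h\cdot\nu+C|h|^{1+\alpha}\big)_+^s\qquad\text{for }|h|<\tfrac14,
\end{equation}
where $C=C(N,s,p,\delta,\tau)$.
\end{theorem}

Our second result concerns minimizers, that is, functions $u\in W^{s,p}(\R^N)$ which minimize \eqref{energy} among those agreeing with $u$ outside $\Om$.

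\begin{theorem}[Minimizers]\label{thm:min}
Let $0<s<1$ and $1<p<\infty$. Every nonnegative minimizer $u$ of \eqref{energy} is a viscosity solution of \eqref{FB} with $f=0$ and $Q=c(N,s,p)\Lambda^{1/p}$. The free boundary is a $C^{1,\alpha}$ hypersurface near each of its points at which $\{u>0\}$ or $\{u=0\}$ contains a tangent ball. In particular, it is $C^{1,\alpha}$ on a relatively open and dense subset of $F(u)$.
\end{theorem}

Our exponent $\alpha$ is small and not explicit. We do not estimate the dimension of the remaining part of $F(u)$. We next describe the two tools behind these theorems.

\subsection{Hopf-type comparison principle}

A Hopf-type comparison principle turns a gap between two solutions in the interior into a gap at the boundary. The relevant earlier work is as follows.

\begin{itemize}
\item \textbf{Local operators.} Giacomoni, Schindler and Tak\'a\v c \cite{GST} proved such a principle for singular $p$-Laplace equations by linearizing near the boundary. Carrying an interior gain to the free boundary is also the basic step in \cite{Ca,DS}.

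\item \textbf{Nonlocal operators.} For the fractional $p$-Laplacian there is a Hopf lemma \cite{DQ}, and there are strong comparison principles; see for instance \cite{Ja,IMP,BRS,YZ}. They concern interior points or a fixed domain. We need a gain proportional to the gap, up to a boundary which is unknown.

\item \textbf{Mixed local-nonlocal operators.} Dhanya and Pramanik \cite{DhP} linearize the equation and use as a barrier the solution of an infinite semipositone problem, whose right-hand side contains $-\theta z^{-\gamma}$ with $\delta<\gamma<1$. Near the boundary this term dominates both the singular reaction and the nonlocal part of the operator.
\end{itemize}

We take the last idea from \cite{DhP}. In our setting the barrier is explicit. Set
\[
\beta:=\tfrac12s(1-\delta).
\]
If $\psi$ is smooth and $\eps$-close to $x_N$, then $z=(\psi+\eps\psi_+^{1+\beta})_+^s$ satisfies locally an inequality $\ps z\le\eps(C-cz^{-\gamma})$ in $\{z>0\}$, with $\gamma=\frac{1+\delta}2$. Hence contact points with $z$ cannot approach the free boundary from inside. The same device is used repeatedly for the linearized problem.

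Writing $u=(x_N+\eps g)_+^s$ and letting $\eps\to0$ leads formally to
\begin{equation}\tag{$L$}\label{L}
\mathrm{P.V.}\int_H(g(y)-g(x))\ka(x,y)\,dy=0\ \text{ for }x_N>0,\qquad \pa_Ng=0\ \text{ on }\pa H,
\end{equation}
where $H=\{x_N\ge0\}$ and
\[
\ka(x,y)=s(p-1)\,|y_N^s-x_N^s|^{p-2}\,y_N^{s-1}\,|x-y|^{-N-sp}.
\]
For $p\ne2$ this kernel vanishes or blows up on a hyperplane. Its order at the diagonal is $2-p(1-s)$, which may be negative. We therefore do not prove compactness of the functions $g$ in advance. Instead we keep three limits: the two half-relaxed limits of Barles and Perthame \cite{BP}, and the weak limit.

\begin{definition}\label{def:relaxed}
A \emph{relaxed function} is a triple $\bg=(\ug,g,\og)$ on $H$ with $\ug$ lower semicontinuous, $\og$ upper semicontinuous, $\ug\le\og$ everywhere, $g$ measurable, $\ug\le g\le\og$ a.e., and $|\ug|+|\og|\le C(1+|x|)^{1+\beta}$. Sums are taken componentwise, and $-\bg:=(-\og,-g,-\ug)$.

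We call $\bg$ a \emph{supersolution} of \eqref{L} if the following holds whenever $\phi$ is $C^2$ near $x\in H$ and $\ug-\phi$ has a local minimum at $x$ relative to $H$.
\begin{itemize}
\item[(S1)] If $x_N>0$, then $\int_H(g-\la)\ka(x,y)\,dy\le0$, where $\la(y)=\ug(x)+\na\phi(x)\cdot(y-x)$.
\item[(S2)] If $x_N=0$, then $\pa_N\phi(x)\le0$.
\end{itemize}
We call $\bg$ a \emph{solution} if $\bg$ and $-\bg$ are supersolutions.
\end{definition}

The negative part of the integrand in (S1) is integrable, by \eqref{moment} below. Let $B^*=B_{1/8}(\frac34e_N)$, $B_R^+=B_R\cap H$, and
\[
\mathcal T(\bg)=\sum_{j\ge1}2^{-j(1+s)}\sup_{B_{2^j}^+}(-\ug)_+.
\]

\begin{theorem}[Comparison principle]\label{thm:comp}
Let $\bg^1$ and $-\bg^2$ be supersolutions of \eqref{L}, and let $\bD=\bg^1-\bg^2$.
\begin{itemize}
\item[(a)] $\bD$ is a supersolution.
\item[(b)] There are $\eta_0,c_0>0$, depending only on $N,s,p,\delta$, such that if $\uD\ge0$ in $B_1^+$, $\mathcal T(\bD)\le\eta_0$ and the mean of $D$ over $B^*$ is at least $1$, then $\uD\ge c_0$ in $B_{1/4}^+$, including on $\pa H$.
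\end{itemize}
\end{theorem}

\subsection{Liouville theorem}

The second tool classifies the solutions of \eqref{L} with slightly superlinear growth. It also shows that the three limits coincide, so that compactness is recovered at the end.

\begin{theorem}[Liouville theorem]\label{thm:liou}
There is $\alpha_0=\alpha_0(N,s,p,\delta)\in(0,\beta)$ such that every solution of \eqref{L} with $|\ug|+|\og|\le C(1+|x|)^{1+\alpha_0}$ satisfies $\ug=\og=a+b\cdot x'$ for some $a\in\R$ and $b\in\R^{N-1}$.
\end{theorem}

The linearization scheme is De Silva's \cite{DS}, and for $p=2$ a problem of the form \eqref{L} appears in \cite{RW}. The dyadic form of the induction comes from \cite{CRSa}, and the use of a Liouville theorem with controlled growth from \cite{Se}. Lemmas \ref{lem:normal} and \ref{lem:blowup} are modelled on Caffarelli's asymptotic lemma at points with a tangent ball \cite{Ca}.

Theorems \ref{thm:comp} and \ref{thm:liou} are proved in Sections \ref{sec:comp} and \ref{sec:liou}, Theorem \ref{thm:flat} in Section \ref{sec:flat}, and Theorem \ref{thm:min} in Section \ref{sec:min}. Appendix \ref{app} contains three elementary lemmas on the operator.

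\smallskip
\textbf{Notations.}
\begin{itemize}
\item $x=(x',x_N)$, $\jp{x}=1+|x|$ and $B_r^+(x)=B_r(x)\cap H$.
\item $(g)_E$ is the mean of $g$ over $E$, and $m(h)=\min\{|h|^2,|h|^{1+\beta}\}$.
\item $w=u^{1/s}$, and likewise $w_k=u_k^{1/s}$ and $w_r=u_r^{1/s}$.
\item $\Theta_z(t)=J(t_+^s-z^s)$ for $z>0$. It is nondecreasing, and $\ka(x,y)=\Theta_{x_N}'(y_N)K(y-x)$.
\item A continuous function $g$ is identified with the triple $(g,g,g)$.
\end{itemize}

\section{Comparison principle}\label{sec:comp}

For $\theta>0$ and $b\in\pa H$ we have
\begin{equation}\label{scaling}
\ka(\theta x+b,\theta y+b)=\theta^{-N-1-s}\ka(x,y).
\end{equation}
By Lemma \ref{lem:annulus}, uniformly in $x_N>0$ and $\rho>0$,
\begin{equation}\label{moment}
\int_{\rho\le|y-x|<2\rho}\ka(x,y)\,dy\le C\rho^{-1-s},\qquad\text{hence}\qquad\int_Hm(y-x)\ka(x,y)\,dy\le C.
\end{equation}
If $\bg$ is a supersolution, so are its positive multiples and $\bg(\theta\,\cdot+b)$. We say that (S1) holds \emph{with error $E$} if its right-hand side is replaced by $E$. In that case $r^{-1}\bg(r\,\cdot)$ satisfies (S1) with error $r^sE$. Adding an affine function preserves (S1). Adding an affine function of $x'$ also preserves (S2).

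The first lemma is the linearized form of the semipositone barrier.

\begin{lemma}\label{lem:barrier}
Let $\rho,\eta\in(0,1]$ and $x\in B_L^+$ with $x_N>0$. Let $\bg$ be a relaxed function with $g\ge-L\jp y^{1+\beta}$ and $\ug(x)\le L$, and let $\|\phi\|_{C^2(B_\rho(x))}\le L$. Suppose that $\ug-\phi-\eta y_N^{1+\beta}$ attains its minimum over $B_\rho^+(x)$ at $x$. Let $\la$ be the affine function in \textup{(S1)} for the test function $\phi+\eta y_N^{1+\beta}$. Then
\[
\int_H(g-\la)\ka(x,y)\,dy\ge c\,\eta\,x_N^{\beta-s}-C,
\]
where $c>0$ depends only on $N,s,p,\delta$, and $C$ depends also on $L$ and $\rho$.
\end{lemma}

\begin{proof}
The function $q(y)=y_N^{1+\beta}-x_N^{1+\beta}-(1+\beta)x_N^\beta(y_N-x_N)$ is nonnegative by convexity. By \eqref{scaling} and \eqref{moment}, $\int_Hq\,\ka(x,y)\,dy=c\,x_N^{\beta-s}$ with $0<c<\infty$. Moreover $g-\la-\eta q\ge-Cm(y-x)$. In $B^+_\rho(x)$ this follows from minimality, and elsewhere from the bounds. Now use \eqref{moment}.
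\end{proof}

\begin{lemma}\label{lem:linear}
Suppose that $\bg$ satisfies \textup{(S1)} with some error $E$, and $\ug\ge0$ on $\pa H\cap B_2$. Then $\ug\ge-Ax_N$ in $B_1^+$ for some $A>0$.
\end{lemma}

\begin{proof}
Let $S=1+\sup_{B_2^+}|\ug|$, $0<t_0\le\frac14$ and $A=S/t_0$. For $z\in\pa H\cap B_1$ consider
\[
\ug(y)+Ay_N+16S|y'-z'|^2-y_N^{1+\beta}\qquad\text{on }\overline{B_1^+(z)}.
\]
This is nonnegative where $y_N=0$, where $y_N\ge t_0$, and where $|y'-z'|\ge\frac14$. A negative minimum would be attained at a point $x$ with $0<x_N<t_0$ and $B_{1/2}(x)\subset B_1(z)$. There $\ug(x)+Ax_N\le1$. Since $Ay_N\ge0$, Lemma \ref{lem:barrier} applies to $\bg+Ay_N$ with constants independent of $A$ and $z$. It gives $E\ge ct_0^{\beta-s}-C$, which is false for small $t_0$. So the function is nonnegative, and we evaluate it at $y'=z'$.
\end{proof}

\begin{lemma}[Hopf-type estimate]\label{lem:hopf}
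There are $\eta_0,c_0>0$ with the following property. Suppose that $\bg$ satisfies \textup{(S1)} with error $\eta_0$, that $\ug\ge0$ in $B_1^+$, $\mathcal T(\bg)\le\eta_0$ and $(g)_{B^*}\ge1$. Then $\ug\ge c_0x_N$ in $B_{1/4}^+$. If \textup{(S2)} holds as well, then $\ug\ge c_0$ in $B_{1/4}^+$.
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(B_{1/2})$ be radial, with $0\le\chi\le1$ and $\chi=1$ in $B_{1/4}$. Take $\phi=c_0\chi x_N$ for the first assertion and $\phi=c_0\chi(1+x_N)$ for the second. Suppose that $\ug-\phi$ has a negative minimum $-\mu$ over $\overline{B_{1/2}^+}$, attained at $x$. Then $\phi(x)>0$. In the first case this forces $x_N>0$. In the second case (S2) does, because $\pa_N\phi=c_0\chi$ on $\pa H$. Write
\[
g-\la=(g-\phi+\mu)+(\phi-\mu-\la).
\]
The first term is nonnegative in $B_1^+$ and at least $g$ outside $B_{1/2}$. The second is at least $-Cc_0m(y-x)$. Since $\ka(x,\cdot)\ge c$ on $B^*$, (S1) and \eqref{moment} give $\eta_0\ge c-C\eta_0-Cc_0$. This is false if $\eta_0$ and $c_0$ are small.
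\end{proof}

The next lemma converts (S2) into a condition on averages, which is stable under addition.

\begin{lemma}\label{lem:normal}
Let $\bg$ be a supersolution, and suppose that the restriction of $\ug$ to $\pa H$ is touched from below at $x_0$ by a $C^2$ function. Then
\[
\limsup_{r\to0}\ r^{-1}\big((g)_{x_0+rB^*}-\ug(x_0)\big)\le0.
\]
\end{lemma}

\begin{proof}
Let $x_0=0$. Choose $\psi\in C_c^2(\R^{N-1})$ with $\psi(0)=\ug(0)$ and $\psi\le\ug$ on $\pa H\cap B_2$. Put $\bD=\bg-\psi(x')$. It satisfies (S1) with a finite error, by \eqref{moment}. By the symmetry of $B^*$ we have $(\psi)_{rB^*}=\psi(0)+O(r^2)$. So it suffices to rule out that $(D)_{rB^*}\ge\mu r$ for some $\mu>0$ along a sequence $r\to0$.

Let $\ell=\liminf\uD(x)/x_N$ as $x\to0$ with $x_N>0$. Lemma \ref{lem:linear} gives $\ell>-\infty$, and (S2) gives $\ell\le0$. Put $\ell'=\ell-c_0\mu/2<0$ and
\[
\bD_r(x)=(\mu r)^{-1}\big(\bD(rx)-\ell'rx_N\big).
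\]
For some $\rho>0$ we have $\uD_r\ge0$ in $B_{\rho/r}^+$, and everywhere $\uD_r\ge-Cr^{-1}\jp{rx}^{1+\beta}$. Hence $\mathcal T(\bD_r)=O(r^s)$. The error in (S1) is also $O(r^s)$, and $(D_r)_{B^*}\ge1$. For small $r$ in the sequence, Lemma \ref{lem:hopf} gives $\uD_r\ge c_0x_N$ in $B_{1/4}^+$. Thus $\ell\ge\ell'+c_0\mu>\ell$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:fatou}
Let $x_n\to x$ with $x_N>0$, let $\la_n\to\la$ be affine, and let $g_n\to g$ weakly-$*$ in $L^\infty_{loc}(\{y_N>0\})$. If $g_n-\la_n\ge-Cm(\cdot-x_n)$ on $H$, then
\[
\int_H(g-\la)\ka(x,y)\,dy\le\liminf_n\int_H(g_n-\la_n)\ka(x_n,y)\,dy.
\]
\end{lemma}

\begin{proof}
By \eqref{scaling} and dominated convergence, $\int m(y-x)\ka(x,y)\,dy$ is continuous in $x$. So we may add $Cm(y-x_n)$ and work with nonnegative integrands. Their integrals converge on compact subsets of $\{y_N>0,\ y_N\ne x_N\}$, where the kernels converge uniformly. We conclude by exhaustion.
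\end{proof}

\noindent\textbf{\textit{Proof of Theorem \ref{thm:comp}:}} Part (b) follows from (a) and Lemma \ref{lem:hopf}. For (a) we change notation and show that the sum of two supersolutions $\bg^1,\bg^2$ is a supersolution. Let $\ug^1+\ug^2-\phi$ have a local minimum at $x$. Subtracting $|y-x|^2$ from $\phi$, we may assume that it is strict.

If $x_N>0$, set $\tilde\phi=\phi$. If $x_N=0$, suppose for a contradiction that $\pa_N\phi(x)>0$. Replace $\phi$ by $\phi-\frac12\pa_N\phi(x)y_N$ and set $\tilde\phi=\phi+y_N^{1+\beta}$. We still have $\pa_N\phi(x)>0$. In both cases $\ug^1+\ug^2-\tilde\phi$ has a strict minimum at $x$ over some $\overline{B_\rho^+(x)}$.

We double the variables along the group in \eqref{scaling}. Let $(y_n,\theta_n,b_n)$ minimize
\[
\ug^1(y)+\ug^2(\theta y+b)-\tilde\phi(y)+n\big((\theta-1)^2+|b|^2\big)
\]
over $y\in\overline{B_\rho^+(x)}$, $\theta\in[\frac12,2]$ and $b\in\pa H\cap\overline{B_1}$. Put $\bg_n^2=\bg^2(\theta_n\,\cdot+b_n)$, which is a supersolution. By lower semicontinuity and strictness,
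\[
(y_n,\theta_n,b_n)\to(x,1,0),\qquad a_n:=\ug^1(y_n)+\ug_n^2(y_n)\to\ug^1(x)+\ug^2(x).
\]
Also, $\ug^1+\ug_n^2-\tilde\phi$ attains its minimum over $\overline{B_\rho^+(x)}$ at $y_n$. From now on $n$ is large.

\step{Case I: $y_n\notin\pa H$.} In the variables $y$ and $z=\theta y+b$, the penalization is a smooth function $W(y,z)$ near the minimum point. Freezing one variable at a time, we obtain smooth functions touching $\ug^1$ and $\ug_n^2$ from below at $y_n$. Their gradients add up to $\na\tilde\phi(y_n)$, because $W(y,\theta_ny+b_n)$ is constant. Adding the two inequalities (S1),
\begin{equation}\label{sum}
\int_H(g^1+g_n^2-\la_n)\ka(y_n,y)\,dy\le0,\qquad\la_n(y)=a_n+\na\tilde\phi(y_n)\cdot(y-y_n).
\end{equation}
If $x_N>0$, then $g^1+g_n^2-\la_n\ge-Cm(\cdot-y_n)$ with $C$ independent of $n$. Lemma \ref{lem:fatou} then gives (S1) for the sum, as required. If $x_N=0$, then $y_n$ approaches $\pa H$, and \eqref{sum} contradicts Lemma \ref{lem:barrier} for large $n$.

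\step{Case II: $y_n\in\pa H$.} This occurs only if $x_N=0$. Varying $y\in\pa H$ and $b$, we see that the restrictions of $\ug^1$ and $\ug_n^2$ to $\pa H$ are touched from below at $y_n$ by $C^2$ functions. By Lemma \ref{lem:normal},
\[
(g^1+g_n^2)_{y_n+rB^*}-a_n\le o(r).
\]
By minimality, the left-hand side is at least $(\phi)_{y_n+rB^*}-\phi(y_n)=\frac34r\,\pa_N\phi(y_n)+O(r^2)$. This contradicts $\pa_N\phi(y_n)>0$, and (S2) follows.\hfill\qed

\section{Liouville theorem}\label{sec:liou}

We first show that weak smallness of the middle component controls the other two.

\begin{lemma}\label{lem:weak}
Let $\bD_j$ be supersolutions with $|\uD_j|+|\oD_j|\le L\jp x^{1+\beta}$, and suppose that $D_j\to0$ in distributions on $\{x_N>0\}$. Then $\liminf_j\inf_{B_1^+}\uD_j\ge0$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, $\uD_j(z_j)\le-\mu$ with $z_j\in B_1^+$ and $0<\mu\le1$. Let $\eta=\mu/12$ and $\phi_j(y)=\eta y_N-A|y-z_j|^2$. Let $x_j$ minimize $\uD_j-\phi_j-\eta y_N^{1+\beta}$ over $\overline{B_1^+(z_j)}$. Comparing with the value at $z_j$ gives
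\[
\uD_j(x_j)+A|x_j-z_j|^2\le-\mu/2.
\]
Fix $A=A(L)$ so large that this forces $|x_j-z_j|<\frac12$. Since $\pa_N\phi_j>0$ on $\pa H$, (S2) shows that $x_j\notin\pa H$. By (S1) and Lemma \ref{lem:barrier}, the points $x_j$ stay at a positive distance from $\pa H$.

Along a subsequence $x_j\to x$, and the affine functions in (S1) converge to some $\la$ with $\la(x)\le-\mu/2$. Lemma \ref{lem:fatou} gives $\int_H(-\la)\ka(x,y)\,dy\le0$. On the other hand, by \eqref{drift},
\[
\int_{|y_N-x_N|>\rho}(-\la)\ka(x,y)\,dy=-\la(x)\int_{|y_N-x_N|>\rho}\ka(x,y)\,dy+o(1)
\]
as $\rho\to0$. The limit is positive or $+\infty$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:small}
There is $\sigma>0$ with the following property. Let $\bD$ be a solution. Let either $\omega=1$, or $\omega=x_N$ and $\uD=\oD=0$ on $\pa H$. Put
\[
\mathcal O(R)=\sup\oD/\omega-\inf\uD/\omega\qquad\text{over }B_R^+\cap\{\omega>0\}.
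\]
If $\mathcal O(R)\le CR^\sigma$ for $R\ge1$, then $\uD=\oD$ is a constant multiple of $\omega$.
\end{lemma}

\begin{proof}
Suppose that $A=\sup_{R\ge1}R^{-\sigma}\mathcal O(R)$ is positive. Choose $R_0\ge1$ with $\mathcal O(R_0)\ge2^{-\sigma}AR_0^\sigma$. After a dilation by $4R_0$ and multiplication by a constant,
\[
\mathcal O(\tfrac14)=1,\qquad\mathcal O(R)\le(8R)^\sigma\quad\text{for }R\ge\tfrac14.
\]
Let $a$ and $b$ be the infimum and supremum defining $\mathcal O(1)$, so that $1\le b-a\le8^\sigma$. One of $D-a\omega$ and $b\omega-D$ has mean at least $\frac38$ over $B^*$. By symmetry we may assume it is the first. We have $\uD-a\omega\ge0$ in $B_1^+$ and $\uD-a\omega\ge-2^j(2^{(j+3)\sigma}-1)$ in $B_{2^j}^+$. Hence
\[
\mathcal T(\bD-a\omega)\le\sum_{j\ge1}2^{-js}\big(2^{(j+3)\sigma}-1\big),
\]
which tends to $0$ with $\sigma$. For small $\sigma$, Lemma \ref{lem:hopf} applies to $\frac83(\bD-a\omega)$. Its first assertion if $\omega=x_N$, and its second if $\omega=1$, give $\uD\ge(a+\frac38c_0)\omega$ in $B_{1/4}^+$. Thus $1\le8^\sigma-\frac38c_0$, which is false for small $\sigma$.
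\end{proof}

\noindent\textbf{\textit{Proof of Theorem \ref{thm:liou}:}} Let $\alpha_0=\frac12\min\{\sigma,\beta\}$. Fix $h\in\pa H$ and put $\bD=\bg(\cdot+h)-\bg$. This is a solution by Theorem \ref{thm:comp}.

\step{Step 1: $S(R):=\sup_{B_R^+}(|\uD|+|\oD|)\le CR^{2\alpha_0}$ for $R\ge1$.} Otherwise $R_j^{-2\alpha_0}S(R_j)\to\infty$ for some $R_j\to\infty$. Replace $R_j$ by a radius at which $R^{-1-\beta}S(R)$ is at least half of its finite supremum over $R\ge R_j$. The divergence persists, and now $S(R)\le2S(R_j)(R/R_j)^{1+\beta}$ for $R\ge R_j$.

The solutions $\bD_j=\bD(R_j\,\cdot)/S(R_j)$ therefore satisfy $|\uD_j|+|\oD_j|\le2\jp x^{1+\beta}$. For $\zeta\in C_c^\infty(\{x_N>0\})$,
\[
\Big|\int D_j\zeta\,dx\Big|=\frac1{S(R_j)}\Big|\int g(R_jx)\big(\zeta(x-h/R_j)-\zeta(x)\big)dx\Big|\le\frac{CR_j^{\alpha_0}}{S(R_j)}\to0.
\]
Lemma \ref{lem:weak}, applied to $\pm\bD_j$, shows that $\uD_j$ and $\oD_j$ tend to $0$ uniformly in $B_1^+$. This contradicts their normalization.

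\step{Step 2: Conclusion.} By Step 1 and Lemma \ref{lem:small} with $\omega=1$,
\[
\ug(\cdot+h)-\og=\og(\cdot+h)-\ug=c(h)
\]
is constant. Taking $h=0$ gives $\ug=\og$, so we may take $g$ continuous. Then $c(h)$ is additive and continuous, and $g=a+b\cdot x'+g_0(x_N)$ with $g_0(0)=0$.

The function $g_0$ is a solution. By Lemma \ref{lem:linear} for $\pm g_0$ and the growth bound, $|g_0(x_N)|\le Cx_N(1+x_N)^{\alpha_0}$. Lemma \ref{lem:small} with $\omega=x_N$ gives $g_0=\ell x_N$. Finally, (S2) for $\pm g_0$ gives $\ell=0$.\hfill\qed

\section{Regularity of flat free boundaries}\label{sec:flat}

Fix $\alpha=\min\{\alpha_0,\tau/2\}$. We say that $u$ is \emph{flat at level $j$} if there is a unit vector $\nu_j$ with
\[
\big(x\cdot\nu_j-2^{-j(1+\alpha)}\big)_+\le w\le\big(x\cdot\nu_j+2^{-j(1+\alpha)}\big)_+\qquad\text{in }B_{2^{-j}}.
\]
If this holds at levels $j$ and $j+1$, evaluating both conditions in the direction of $\nu_j-\nu_{j+1}$ gives
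\begin{equation}\label{tilt}
|\nu_j-\nu_{j+1}|\le8\cdot2^{-j\alpha}.
\end{equation}

\begin{proposition}[Improvement of flatness]\label{prop:improve}
For every $M$ there is $k_0$ with the following property. Let $u$ be a viscosity solution in $B_1$ satisfying \eqref{data}, with $0\in F(u)$ and $Q(0)=1$. If $k\ge k_0$ and $u$ is flat at levels $0,\dots,k$, then it is flat at level $k+1$.
\end{proposition}

\begin{proof}
Suppose that there are counterexamples along a sequence $k\to\infty$. Rotate them so that $\nu_k=e_N$. Put $r=2^{-k}$ and $\eps=r^\alpha$, and let $u_k(x)=r^{-s}u(rx)$ be the rescaled counterexamples. By \eqref{tilt},
\begin{equation}\label{growth}
\big(x_N-C\eps\jp x^{1+\alpha}\big)_+\le w_k\le\big(x_N+C\eps\jp x^{1+\alpha}\big)_+\qquad\text{in }B_{1/r}.
\end{equation}
The rescaled data satisfy
\begin{equation}\label{scaled}
|f_k|\le Mr^{2\beta}u_k^{-\delta},\qquad|Q_k-1|\le Mr^\tau|x|^\tau,\qquad\Tail(u_k,1/r)\le Mr^s,
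\end{equation}
and $r^{2\beta},r^\tau,r^s$ are all $o(\eps)$.

Let $g_k=(w_k-x_N)/\eps$. Along a subsequence, $g_k\to g$ weakly-$*$ in $L^\infty_{loc}(\{x_N>0\})$. Define
\begin{align*}
\ug(x)&=\inf\{\liminf g_k(x_k):x_k\to x\},\\
\og(x)&=\sup\{\limsup g_k(x_k):x_k\to x,\ x_k\in\overline{\{u_k>0\}}\}.
\end{align*}
By \eqref{growth}, $\bg=(\ug,g,\og)$ is a relaxed function on $H$, bounded by $C\jp x^{1+\alpha}$. Outside $H$ we have $\ug=+\infty$, while the sets $\overline{\{u_k>0\}}$ have no limit points there. We show that $\bg$ is a solution, passing to further subsequences when needed.

\step{Step 1: Two estimates.} Let $x_k$ be bounded with $z=w_k(x_k)>0$, and write $\Theta=\Theta_z$. Let $P$ be affine with $P(x_k)=z$ and $|P-y_N|\le C\eps\jp y$. Summing Lemma \ref{lem:annulus} over dyadic annuli gives, for $\rho\le1$,
\begin{equation}\label{near}
\int_{B_\rho(x_k)}\big|\Theta\big(P\pm C\eps|y-x_k|^2\big)-\Theta(P)\big|K(y-x_k)\,dy\le C\eps\rho^{1-s}.
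\end{equation}
Similarly, for every $R>0$,
\begin{equation}\label{far}
\int_{|y-x_k|>R}|\Theta(w_k)-\Theta(P)|K(y-x_k)\,dy\le C\eps\big(R^{-1-s}+R^{\alpha-s}\big)+Cr^s.
\end{equation}
Indeed, on the part of an annulus of radius $\varrho$ inside $B_{1/r}$, \eqref{growth} allows us to use Lemma \ref{lem:annulus} with $a=C\eps(1+\varrho)^{1+\alpha}$, which is at most $C\varrho$ for large $k$. Outside $B_{1/r}$ the integral is $O(r^s)$ by \eqref{scaled}.

\step{Step 2: The interior condition.} Let $\ug-\phi$ have a strict local minimum at $x$ with $x_N>0$, and let $\la$ be as in (S1). Then $g_k-\phi$ attains its minimum over a fixed ball around $x$ at points $x_k\to x$, with $g_k(x_k)\to\ug(x)$. Put
\[
\la_k(y)=g_k(x_k)+\na\phi(x_k)\cdot(y-x_k),\qquad P=y_N+\eps\la_k.
\]
Lemma \ref{lem:touch} and \eqref{scaled} give $\int(\Theta(w_k)-\Theta(P))K(y-x_k)\,dy\le o(\eps)$. Near $x_k$ we have $w_k\ge P-C\eps|y-x_k|^2$. By \eqref{near} and \eqref{far}, for small $\rho$ and large $R$,
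\[
\frac1\eps\int_{\rho<|y-x_k|<R}(\Theta(w_k)-\Theta(P))K(y-x_k)\,dy\le C\rho^{1-s}+CR^{\alpha-s}+o(1).
\]
In this region $K$ is bounded and $|\Theta(w_k)-\Theta(P)|\le\Theta(y_N+C\eps)-\Theta(y_N-C\eps)$. By \eqref{telescope}, the contribution of the slabs $\{|y_N|<\eta\}$ and $\{|y_N-x_N|<\eta\}$ has a limit superior in $k$ which tends to $0$ with $\eta$. The integrand vanishes for $y_N\le-\eta$. On the rest of the region,
\[
\eps^{-1}(\Theta(w_k)-\Theta(P))=\big(\Theta_{x_N}'(y_N)+o(1)\big)(g_k-\la_k)
\]
uniformly. Letting $k\to\infty$ and then $\eta\to0$, we get
\[
\int_{H\cap\{\rho<|y-x|<R\}}(g-\la)\ka(x,y)\,dy\le C\rho^{1-s}+CR^{\alpha-s}.
\]
This yields (S1). The proof for $-\bg$ is the same with the inequalities reversed.

\step{Step 3: The boundary condition.} Suppose that (S2) fails at $x\in\pa H$. As in the proof of Theorem \ref{thm:comp}, there is $\phi$ with $\pa_N\phi(x)>0$ such that $\ug-\phi-(y_N)_+^{1+\beta}$ has a strict local minimum at $x$. Let $G(t)=t+\eps t_+^{1+\beta}$. Locally uniformly,
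\[
\eps^{-1}\big(G^{-1}(w_k)-y_N\big)=g_k-(y_N)_+^{1+\beta}+o(1).
\]
Hence there are points $x_k\to x$, bounded constants $c_k$ and a fixed $\rho>0$ such that
\[
w_k\ge G(\psi)\ \text{ in }B_\rho(x_k),\qquad w_k(x_k)=G(\psi(x_k)),\qquad\psi:=y_N+\eps(\phi+c_k).
\]
Put $t=\psi(x_k)$. Then $t\ge0$ and $t\to0$.

If $t=0$, then $x_k\in F(u_k)$ and $u_k\ge\psi_+^s$ near $x_k$. Definition \ref{def:visc} gives $|e_N+\eps\na\phi(x_k)|\le1+o(\eps)$. For large $k$ this contradicts $\pa_N\phi(x)>0$.

If $t>0$, let $P$ be the first-order Taylor polynomial of $G(\psi)$ at $x_k$, and let $\tilde P=G(t)+G'(t)(\psi-t)$. By convexity,
\[
w_k\ge G(\psi)\ge\tilde P\ge P-C\eps|y-x_k|^2\qquad\text{in }B_\rho(x_k).
\]
On $B_{t/2}(x_k+2te_N)$ we have $t\le\psi-t\le3t$, so $G(\psi)-\tilde P\ge c\eps t^{1+\beta}$. There both functions take values in $[G(t)+\frac t2,5t]$, an interval on which $\Theta'\ge ct^{s(p-1)-1}$. Therefore
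\[
\int_{B_\rho(x_k)}\big(\Theta(G(\psi))-\Theta(\tilde P)\big)K(y-x_k)\,dy\ge c\eps t^{\beta-s}.
\]
Combining this with \eqref{near}, \eqref{far}, Lemma \ref{lem:touch} and \eqref{scaled}, we obtain
\begin{equation}\label{semipositone}
\eps\big(ct^{\beta-s}-C\big)\le\int(\Theta(w_k)-\Theta(P))K(y-x_k)\,dy\le o(\eps)\,t^{-s\delta}.
\end{equation}
Since $s-\beta>s\delta$ and $t\to0$, this is impossible for large $k$. Thus (S2) holds.

For $-\bg$ we use $G(t)=t-\eps t_+^{1+\beta}$, which is increasing on the bounded range in question, and we maximize over $\overline{\{u_k>0\}}$. This gives $w_k\le G(\psi)_+\le\psi_+$ in $B_\rho(x_k)$, with $x_k\in\overline{\{u_k>0\}}$. If $t=0$, Definition \ref{def:visc}(ii) applies. If $t>0$, concavity gives \eqref{semipositone} with the sign of the integral reversed.

\step{Step 4: Conclusion.} By Theorem \ref{thm:liou}, $\ug=\og=a+b\cdot x'$ on $H$. Since $0\in F(u_k)$ and $g_k(0)=0$, we have $a=0$. By the definition of $\ug$ and $\og$, for large $k$,
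\[
\big(x_N+\eps b\cdot x'-\tfrac\eps8\big)_+\le w_k\le\big(x_N+\eps b\cdot x'+\tfrac\eps8\big)_+\qquad\text{in }B_1.
\]
The vector $(\eps b,1)$ has length $1+O(\eps^2)$, and $\frac18<2^{-1-\alpha}$. So $u$ is flat at level $k+1$, a contradiction.
\end{proof}

\noindent\textbf{\textit{Proof of Theorem \ref{thm:flat}:}} Let $x_0\in F(u)$ with $|x_0'|<\frac12$. By flatness, $|x_0\cdot e_N|\le\eps_0$. The function $v(x)=4^su(x_0+x/4)/Q(x_0)$ satisfies \eqref{data} with a constant $M'$ controlled by $M$. Its free boundary datum equals $1$ at the origin, and
\[
(x_N-C\eps_0)_+\le v^{1/s}\le(x_N+C\eps_0)_+\qquad\text{in }B_1.
\]
Take $k_0=k_0(M')$, enlarged so that $8\sum_{j\ge k_0}2^{-j\alpha}\le\frac12$. If $\eps_0$ is small, $v$ is flat at levels $0,\dots,k_0$ with $\nu_j=e_N$. By Proposition \ref{prop:improve} it is flat at every level. By \eqref{tilt}, $\nu_j\to\nu(x_0)$, with $|\nu_j-\nu(x_0)|\le C2^{-j\alpha}$ and $|\nu(x_0)-e_N|\le\frac12$. This proves \eqref{expansion}.

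If $x_1$ is a nearby free boundary point, \eqref{expansion} gives $|(x_1-x_0)\cdot\nu(x_0)|\le C|x_1-x_0|^{1+\alpha}$. Comparing the two descriptions of $\{u>0\}$ at scale $2|x_1-x_0|$ gives $|\nu(x_1)-\nu(x_0)|\le C|x_1-x_0|^\alpha$. Every vertical line with $|x'|<\frac12$ meets $F(u)$, and only in $\{|x_N|\le\eps_0\}$. For small $\eps_0$ the first estimate shows that it does so exactly once. The two estimates then show that the resulting graph is $C^{1,\alpha}$.\hfill\qed

\section{Free boundary of minimizers}\label{sec:min}

We use three known results. In the first two, $v\ge0$ is a minimizer in $B_5$.
\begin{itemize}
\item[(R1)] (Cozzi \cite{Co}) The function $v$ is continuous in $B_5$ and, for some $\vartheta\in(0,1)$,
\begin{gather*}
\sup_{B_1}v\le C\big(\inf_{B_1}v+\Lambda^{1/p}\big),\\
[v]_{C^{0,\vartheta}(B_1)}\le C\big(\sup_{B_2}v+\Tail(v,2)^{\frac1{p-1}}+\Lambda^{1/p}\big).
\end{gather*}
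\item[(R2)] Comparison with $v-t\zeta$, $\zeta\ge0$, shows that $\ps v\le0$ in $B_5$. So the Caccioppoli inequality for subsolutions \cite{DKP} holds: if $v\le L$ in $B_2$, $\Tail(v,2)\le L$ and $\frac12\le\varrho<\varrho'\le1$, then
\[
\iint_{B_\varrho\times B_\varrho}|v(x)-v(y)|^pK(x-y)\,dx\,dy\le\frac{C(L)}{(\varrho'-\varrho)^{N+p}}\int_{B_{\varrho'}}v\,dx.
\]
\item[(R3)] (Del Pezzo--Quaas \cite{DQ}) Let $0\le v\in W^{s,p}(\R^N)$ be a positive solution of $\ps v=0$ in a ball $B$, continuous on $\overline B$, with $v(x_0)=0$ at some $x_0\in\pa B$. Then $v\ge c\operatorname{dist}(\cdot,\R^N\setminus B')^s$ near $x_0$, for some $c>0$ and some ball $B'\subset B$ tangent at $x_0$.
\end{itemize}

Let $u\ge0$ be a minimizer in $\Om$ and $0\in F(u)$. By continuity, $\ps u=0$ in $\Om\cap\{u>0\}$. The functions $u_r=r^{-s}u(r\,\cdot)$ are minimizers with the same $\Lambda$. By (R1) and scaling, $u\le Cd^s$ near $0$. Consequently, for some $r_0>0$,
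\begin{equation}\label{blowbounds}
u_r\le C|x|^s\ \text{ in }B_{r_0/r},\qquad\Tail(u_r,R)\le C(R^{-s}+r^s).
\end{equation}
By (R1) and (R2), the family $u_r$ is locally bounded in $C^{0,\vartheta}$ and in $W^{s,p}$.

\begin{lemma}[Nondegeneracy]\label{lem:nondeg}
For every $L$ there is $\eta\in(0,1]$ such that a nonnegative minimizer $v$ in $B_5$ with $v\le\eta$ in $B_5$ and $\Tail(v,5)\le L$ vanishes in $B_{1/2}$.
\end{lemma}

\begin{proof}
Let $\varrho_j=\frac12+2^{-j-1}$ and $Y_j=\int_{B_{\varrho_j}}v$. Divide $[\varrho_{j+1},\varrho_j]$ into three equal parts by $\varrho'<\varrho''$. Take $\chi\in C_c^\infty(B_{\varrho'})$ with $0\le\chi\le1$, $\chi=1$ in $B_{\varrho_{j+1}}$ and $|\na\chi|\le C2^j$. We compare $v$ with $(1-\chi)v$, using $|a-b|^p-|a|^p\le C(|a|^{p-1}|b|+|b|^p)$.

Pairs of points in $B_{\varrho''}$ increase the energy by at most
\[
C\iint_{B_{\varrho''}\times B_{\varrho''}}|v(x)-v(y)|^pK(x-y)\,dx\,dy+C^{j+1}Y_j.
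\]
The other pairs increase it by at most $C^{j+1}Y_j$, by the tail bound. Minimality and (R2) give
\[
|\{v>0\}\cap B_{\varrho_{j+1}}|\le C^{j+1}Y_j.
\]
The H\"older estimate in (R1) gives $\sup_{B_{\varrho_j}}v\le CY_j^{\vartheta/(N+\vartheta)}$. Hence $Y_{j+1}\le C^{j+1}Y_j^{1+\vartheta/(N+\vartheta)}$. If $\eta$ is small, so is $Y_0$, and then $Y_j\to0$.
\end{proof}

\begin{lemma}\label{lem:blowup}
Let $\psi\in C^2$ with $\psi(0)=0$ and $\na\psi(0)=e_N$. Suppose that near $0$ either \textup{(i)} $w\ge c\psi_+$ with $c>0$, or \textup{(ii)} $w\le C\psi_+$. Let $\ell$ be the limit inferior in case \textup{(i)}, and the limit superior in case \textup{(ii)}, of $w/\psi$ as $x\to0$ in $\{\psi>0\}$. Then $0<\ell<\infty$, and for all $\eps,R>0$ and all small $r$,
\begin{equation}\label{blowflat}
(\ell x_N-\eps)_+\le w_r\le(\ell x_N+\eps)_+\qquad\text{in }B_R.
\end{equation}
\end{lemma}

\begin{proof}
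By \eqref{blowbounds}, $\ell<\infty$. If $\ell=0$, we are in case (ii) and $u_r\to0$ locally uniformly. This contradicts Lemma \ref{lem:nondeg}, since $0\in F(u_r)$.

\step{Claim:} $w_r\to\ell(x_N)_+$ locally uniformly.

Consider case (i). Any subsequential limit $w_0$ satisfies $w_0\ge\ell(x_N)_+$. Suppose that the inequality is strict on a closed ball $E$ not containing $0$. Choose $\varrho$ with $\overline{B_{2\varrho}}\cap E=\emptyset$, and $\chi\in C_c^\infty(B_\varrho)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. For large $R$ and small $\eta$, set
\[
\psi_r=r^{-1}\psi(r\,\cdot),\qquad\ell_r=\inf_{B_R\cap\{\psi_r>0\}}\frac{w_r}{\psi_r},\qquad\varphi=\ell_r(1+\eta\chi)\psi_r.
\]
Note that $\ell_r\to\ell$ as $r\to0$.

Suppose that $w_r-\varphi$ has a negative minimum $-\mu$ over $\overline{B_\varrho}$, attained at $x$. Then $\psi_r(x)$, $\chi(x)$ and $w_r(x)$ are positive, and $w_r\ge\varphi-\mu$ in $B_R$. Let $P$ be the first-order Taylor polynomial of $\varphi-\mu$ at $x$, and let $\Theta=\Theta_{w_r(x)}$. We have $|\varphi-\mu-P|\le C(\eta+r)|y-x|^2$ in $B_R$. On $E$, the difference $\Theta(w_r)-\Theta(\varphi-\mu)$ is bounded below by a positive constant independent of $R$, $\eta$ and small $r$ in the subsequence. Lemma \ref{lem:touch}, Lemma \ref{lem:annulus} and \eqref{blowbounds} give
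\[
0\ge\int(\Theta(w_r)-\Theta(P))K(y-x)\,dy\ge c-C_R(\eta+r)-C(R^{-s}+r^s).
\]
This is false if $R$ is large and then $\eta$ and $r$ are small. Thus $w_r\ge\ell_r(1+\eta)\psi_r$ near $0$. This gives $\ell\ge\ell_r(1+\eta)$, which is impossible as $r\to0$.

In case (ii), define $\ell_r$ by a supremum, take $\varphi=\ell_r(1-\eta\chi)\psi_r$, and maximize $w_r-\varphi$ over $\overline{B_\varrho}\cap\{\psi_r\ge0\}$. At a positive maximum $\mu$, the values of $\psi_r$, $\chi$ and $w_r$ are again positive, and $w_r\le(\varphi+\mu)_+$ in $B_R$. The same computation with the inequalities reversed proves the claim.

Finally, we apply Lemma \ref{lem:nondeg} in small balls of fixed radius contained in $\{x_N<0\}$. It shows that, for small $r$, $u_r$ vanishes on any given compact subset of $\{x_N<0\}$. Together with the claim, this gives \eqref{blowflat}.
\end{proof}

\noindent\textbf{\textit{Proof of Theorem \ref{thm:min}:}} We first show that the constant $\ell$ in Lemma \ref{lem:blowup} is universal. Write $U=(x_N)_+^s$, $u_0=\ell^sU$ and $\hat v(x,y)=v(x)-v(y)$.

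\step{Step 1: $u_r\to u_0$ in $W^{s,p}(B_2)$.} Let $0\le\chi\in C_c^\infty(B_3)$ equal $1$ in $B_2$, and let $\zeta_r=\chi(u_r-u_0)$. Then $|\zeta_r|\le o(1)\chi$, and $\zeta_r\rightharpoonup0$ in $W^{s,p}(\R^N)$. Since $\ps u_r\le0$,
\[
|\langle\ps u_r,\zeta_r\rangle|\le o(1)\,|\langle\ps u_r,\chi\rangle|=o(1).
\]
By weak convergence, also $\langle\ps u_0,\zeta_r\rangle\to0$. Subtract, and discard the terms containing an undifferenced factor $u_r-u_0$. These tend to zero by \eqref{blowbounds} and the local energy bound. We are left with
\[
\iint_{B_4\times B_4}\chi(x)\big(J(\hat u_r)-J(\hat u_0)\big)(\hat u_r-\hat u_0)K(x-y)\,dx\,dy\to0.
\]
The strong convergence follows from the usual monotonicity inequalities for $J$.

\step{Step 2: Identification of $\ell$.} Fix $X\in C_c^\infty(B_1;\R^N)$ with $\int_H\dv X=1$, and let
\[
K_X(x,y)=(\dv X(x)+\dv X(y))K(x-y)+(X(x)-X(y))\cdot\na K(x-y).
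\]
Then $|K_X|\le CK(x-y)$. Differentiating the energy of $u_r\circ(I+tX)^{-1}$ at $t=0$ gives
\[
\iint|\hat u_r|^pK_X\,dx\,dy=-2p\Lambda\int_{\{u_r>0\}}\dv X\,dx.
\]
For $y\notin B_2$ we have $K_X=\dv_x(X(x)K(x-y))$, whose integral in $x$ vanishes. So the left-hand side equals $E_X(u_r)$, where
\[
E_X(v)=\iint_{B_2\times B_2}|\hat v|^pK_X\,dx\,dy+2\iint_{B_1\times(\R^N\setminus B_2)}\big(|\hat v|^p-v(y)^p\big)K_X\,dx\,dy.
\]
By Step 1 and \eqref{blowbounds}, $E_X(u_r)\to E_X(u_0)$. By \eqref{blowflat}, the right-hand side tends to $-2p\Lambda$. Therefore $\ell^{sp}E_X(U)=-2p\Lambda$. Thus $\ell^s=c(N,s,p)\Lambda^{1/p}=:Q$. By rotation invariance, the same constant occurs for every normal direction.

\step{Step 3: Conclusion.} Let $\varphi$ be a test function as in Definition \ref{def:visc}, and apply Lemma \ref{lem:blowup} to $\psi=\varphi/|\na\varphi(x_0)|$. We get $|\na\varphi(x_0)|\le\ell$ in case (i) and $|\na\varphi(x_0)|\ge\ell$ in case (ii). So $u$ is a viscosity solution with datum $Q$.

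If $\{u>0\}$ contains a ball tangent at $x_0\in F(u)$, then hypothesis (i) of Lemma \ref{lem:blowup} holds by (R3). If $\{u=0\}$ contains one, then (ii) holds because $u\le Cd^s$. In both cases \eqref{blowbounds} and \eqref{blowflat} show that Theorem \ref{thm:flat} applies to $u_r/Q$ for small $r$.

Finally, every point of $F(u)$ is a limit of points of $\{u>0\}$. Their nearest points in $F(u)$ have a tangent ball inside $\{u>0\}$. So the regular points are dense, and they form a relatively open set by definition.\hfill\qed

\appendix

\section{Estimates for the operator}\label{app}

\begin{lemma}\label{lem:annulus}
Let $P$ be affine with $P(x)=z>0$ and $L^{-1}\le|\na P|\le L$. For $\rho>0$ and $0\le a\le L\rho$,
\[
\int_{\rho\le|y-x|<2\rho}\big(\Theta_z(P+a)-\Theta_z(P-a)\big)K(y-x)\,dy\le Ca\rho^{-1-s},
\]
with $C=C(N,s,p,L)$. Moreover, the first inequality in \eqref{moment} holds.
\end{lemma}

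\begin{proof}
For any nondecreasing $\Theta$,
\begin{equation}\label{telescope}
\int_{t_1}^{t_2}\big(\Theta(t+a)-\Theta(t-a)\big)dt\le2a\big(\Theta(t_2+a)-\Theta(t_1-a)\big).
\end{equation}
Also $|\Theta_z(t)|\le|t-z|^{s(p-1)}$. Bound $K$ by $\rho^{-N-sp}$ and integrate along lines parallel to $\na P$, in a cube of side $4\rho$. The result is at most $Ca\rho^{s(p-1)}\rho^{N-1}\rho^{-N-sp}$. The same computation, with $\int_{t_1}^{t_2}\Theta_z'=\Theta_z(t_2)-\Theta_z(t_1)$, gives \eqref{moment}.
\end{proof}

\begin{lemma}\label{lem:pv}
Let $P$ be affine and nonconstant with $P(x)=z>0$. Then
\begin{equation}\label{halfspace}
\lim_{\rho\to0}\int_{|y-x|>\rho}\Theta_z(P(y))K(y-x)\,dy=0.
\end{equation}
Moreover, for $x_N>0$,
\begin{equation}\label{drift}
\lim_{\rho\to0}\int_{H\cap\{|y_N-x_N|>\rho\}}(y-x)\,\ka(x,y)\,dy=0.
\end{equation}
\end{lemma}

\begin{proof}
Put $\xi(t)=\Theta_z(z+t)$. The function $t_+^s$ solves $\ps v=0$ on the positive half-line \cite[Section 3]{IMS}. That is, $\int_{|t|>\rho}\xi(t)|t|^{-1-sp}dt\to0$. Note that $\xi(t)+\xi(-t)=O(|t|^p)$ as $t\to0$, and that $\int_{\R^{N-1}}K(h',t)\,dh'=c|t|^{-1-sp}$. This gives \eqref{halfspace} with a slab removed in place of a ball. By symmetry, the two truncations differ by $O(\rho^{p-sp})$.

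The tangential components in \eqref{drift} vanish by symmetry. With $z=x_N$, integration by parts shows that the normal component is
\[
c\int_{|t|>\rho}\frac{t\,\xi'(t)}{|t|^{1+sp}}\,dt=c\,sp\int_{|t|>\rho}\frac{\xi(t)}{|t|^{1+sp}}\,dt-c\rho^{-sp}\big(\xi(\rho)+\xi(-\rho)\big).
\]
Both terms tend to $0$.
\end{proof}

The last lemma is a version of the fact that weak solutions are viscosity solutions \cite{KKL}.

\begin{lemma}\label{lem:touch}
Let $u\ge0$ be a continuous weak solution of $\ps u=f$ near $x$, with $u(x)>0$ and $|f|\le\bar f$, where $\bar f$ is continuous at $x$. Let $\varphi\in C^2$ touch $w$ from below at $x$, with $\na\varphi(x)\ne0$. Let $P$ be its first-order Taylor polynomial at $x$, and $\Theta=\Theta_{w(x)}$. Then
\[
\int_{\R^N}\big(\Theta(w)-\Theta(P)\big)K(y-x)\,dy\le\bar f(x).
\]
If $\varphi$ touches from above, the integral is at least $-\bar f(x)$.
\end{lemma}

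\begin{proof}
We treat the first case; the second is symmetric. The negative part of the integrand is integrable, by Lemma \ref{lem:annulus}. In a small ball $B$ around $x$, the function $\phi=\varphi^s-|y-x|^2$ is $C^2$, has nonvanishing gradient, and touches $u$ strictly from below.

We have $|J(a+b)-J(a)|\le C(|a|+|b|)^{p-2}|b|$, and $|\omega\cdot e|^{p-2}$ is integrable on the unit sphere. Subtracting the odd function $J(-\na\phi(y)\cdot h)$, we obtain for $y$ near $x$ and small $\rho'<\rho$,
\[
\Big|\int_{\rho'<|h|<\rho}J(\phi(y)-\phi(y+h))K(h)\,dh\Big|\le C\rho^{p-sp}.
\]

Test the equation with $\zeta=(\phi+\eta-u)_+\mathbf 1_B$, whose support shrinks to $x$ as $\eta\to0$. For $|y-y'|<\rho$, the monotonicity of $J$ gives
\[
J(u(y)-u(y'))(\zeta(y)-\zeta(y'))\le J(\phi(y)-\phi(y'))(\zeta(y)-\zeta(y')).
\]
Therefore
\[
-\int\bar f\zeta\,dy\le\int\zeta(y)\Big(C\rho^{p-sp}+\int_{|y'-y|>\rho}J(u(y)-u(y'))K(y-y')\,dy'\Big)dy.
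\]
The inner integral is continuous in $y$ at $x$. Dividing by $\int\zeta$ and letting $\eta\to0$,
\[
\int_{|y-x|>\rho}\Theta(w(y))K(y-x)\,dy\le\bar f(x)+C\rho^{p-sp}.
\]
Subtract the integral in \eqref{halfspace} and let $\rho\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} H.~W. Alt and L.~A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. \textbf{325} (1981).

\bibitem{BP} G. Barles and B. Perthame, \emph{Discontinuous solutions of deterministic optimal stopping time problems}, RAIRO Mod\'el. Math. Anal. Num\'er. \textbf{21} (1987).

\bibitem{BRS} A. Biswas, S. Roy and A. Sen, \emph{Strong comparison principle and symmetry results for the fractional $p$-Laplacian}, arXiv:2606.08559.

\bibitem{BS} A. Biswas and A. Sen, \emph{Improved H\"older regularity of fractional $(p,q)$-Poisson equation with regular data}, arXiv:2507.09920.

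\bibitem{Ca} L.~A. Caffarelli, \emph{A Harnack inequality approach to the regularity of free boundaries}, Part I, Rev. Mat. Iberoamericana \textbf{3} (1987); Part II, Comm. Pure Appl. Math. \textbf{42} (1989).

\bibitem{CRSa} L.~A. Caffarelli, J.-M. Roquejoffre and O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. \textbf{63} (2010).

\bibitem{CRSi} L.~A. Caffarelli, J.-M. Roquejoffre and Y. Sire, \emph{Variational problems with free boundaries for the fractional Laplacian}, J. Eur. Math. Soc. \textbf{12} (2010).

\bibitem{Co} M. Cozzi, \emph{Regularity results and Harnack inequalities for minimizers and solutions of nonlocal problems: a unified approach via fractional De Giorgi classes}, J. Funct. Anal. \textbf{272} (2017).

\bibitem{DP} D. Danielli and A. Petrosyan, \emph{A minimum problem with free boundary for a degenerate quasilinear operator}, Calc. Var. Partial Differential Equations \textbf{23} (2005).

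\bibitem{DS} D. De Silva, \emph{Free boundary regularity for a problem with right hand side}, Interfaces Free Bound. \textbf{13} (2011).

\bibitem{DR} D. De Silva and J.-M. Roquejoffre, \emph{Regularity in a one-phase free boundary problem for the fractional Laplacian}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{29} (2012).

\bibitem{DSS} D. De Silva, O. Savin and Y. Sire, \emph{A one-phase problem for the fractional Laplacian: regularity of flat free boundaries}, Bull. Inst. Math. Acad. Sin. (N.S.) \textbf{9} (2014).

\bibitem{DQ} L.~M. Del Pezzo and A. Quaas, \emph{A Hopf's lemma and a strong minimum principle for the fractional $p$-Laplacian}, J. Differential Equations \textbf{263} (2017).

\bibitem{DhP} R. Dhanya and S. Pramanik, \emph{Global multiplicity and comparison principles for singular problems driven by mixed local-nonlocal operators}, arXiv:2602.11889.

\bibitem{DKP} A. Di Castro, T. Kuusi and G. Palatucci, \emph{Local behavior of fractional $p$-minimizers}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{33} (2016).

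\bibitem{GST} J. Giacomoni, I. Schindler and P. Tak\'a\v c, \emph{Sobolev versus H\"older local minimizers and existence of multiple solutions for a singular quasilinear equation}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{6} (2007).

\bibitem{GJS} D. Giovagnoli, D. Jesus and L. Silvestre, \emph{$C^{1+\alpha}$ regularity for fractional $p$-harmonic functions}, preprint (2025).

\bibitem{IM} A. Iannizzotto and S. Mosconi, \emph{On boundary regularity for the fractional $p$-Laplacian with unbounded reactions}, arXiv:2607.28436.

\bibitem{IMP} A. Iannizzotto, S. Mosconi and N.~S. Papageorgiou, \emph{On the logistic equation for the fractional $p$-Laplacian}, Math. Nachr. \textbf{296} (2023).

\bibitem{IMS} A. Iannizzotto, S. Mosconi and M. Squassina, \emph{Global H\"older regularity for the fractional $p$-Laplacian}, Rev. Mat. Iberoam. \textbf{32} (2016).

\bibitem{IMS2} A. Iannizzotto, S. Mosconi and M. Squassina, \emph{Fine boundary regularity for the degenerate fractional $p$-Laplacian}, J. Funct. Anal. \textbf{279} (2020).

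\bibitem{Ja} S. Jarohs, \emph{Strong comparison principle for the fractional $p$-Laplacian and applications to starshaped rings}, Adv. Nonlinear Stud. \textbf{18} (2018).

\bibitem{KKL} J. Korvenp\"a\"a, T. Kuusi and E. Lindgren, \emph{Equivalence of solutions to fractional $p$-Laplace type equations}, J. Math. Pures Appl. \textbf{132} (2019).

\bibitem{LN} J.~L. Lewis and K. Nystr\"om, \emph{Regularity of flat free boundaries in two-phase problems for the $p$-Laplace operator}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{29} (2012).

\bibitem{RW} X. Ros-Oton and M. Weidner, \emph{Improvement of flatness for nonlocal free boundary problems}, preprint (2024).

\bibitem{Se} J. Serra, \emph{Regularity for fully nonlinear nonlocal parabolic equations with rough kernels}, Calc. Var. Partial Differential Equations \textbf{54} (2015).

\bibitem{YZ} D. Ye and W. Zhang, \emph{Comparison principles and symmetry for subquadratic fractional $p$-Laplacian equations}, arXiv:2609.02626.

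\end{thebibliography}

\end{document}
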